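\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\g}{\gamma}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{The asymptotic volume of geodesic complements}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is a universal constant $\kappa>0$ such that, in any closed orientable hyperbolic 3--manifold $M$, the complement of almost every closed geodesic of length $\ell$ has hyperbolic volume asymptotic to $\kappa\,\ell^{3/2}/\sqrt{\Vol(M)}$. This follows from an estimate, valid for every geodesic link, which expresses the volume of an orbifold filling of the complement as a sum of local terms.
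\end{abstract}

\section{Introduction}

Let $\g$ be a simple closed geodesic of length $\ell$ in a closed orientable hyperbolic 3--manifold $M$. By work of Kerckhoff and Thurston, $M_\g=M-\g$ has a complete hyperbolic metric \cite{Ko}, and its volume exceeds that of $M$. For short geodesics the increase is close to $\pi\ell/2$ \cite{NZ,HK}. Bridgeman conjectured that it is never more than $\pi\ell$ \cite{Br}. Agol \cite{A} bounded $\Vol(M_\g)$ in terms of the tube radius of $\g$, found numerical counterexamples to the conjecture, and asked how large the increase really is. His bound was improved in \cite{AST} and by Viaggi \cite{V2}, who points out that the behavior for long geodesics remains unclear. Luo and Markovi\'c recently proved that most long closed geodesics are simple \cite{LM}, so the question makes sense for a typical geodesic.

In theorem \ref{main} we answer it for almost every geodesic in every $M$. We show that
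$$\Vol(M_\g)=\kappa\,\frac{\ell^{3/2}}{\sqrt{\Vol(M)}}+O\bigl(\ell^{\frac32-\frac1{200}}\bigr),$$
where $\kappa>0$ does not depend on $M$. The constant is a limit of expected $L^2$--torsions of random lines in a Euclidean cube; we do not know its numerical value. The main tool is theorem \ref{local}, which computes volume, up to a boundary term, from the tangles that a geodesic link cuts out of small balls. It rests on a bound for the spectrum near zero of a triangulated CAT($-1$) 3--manifold which is polynomial in the size of the triangulation. At the scale $\ell^{-1/2}$, a typical geodesic looks like a Poisson line process, as Athreya, Lalley, Sapir and Wroten showed for surfaces \cite{ALSW}. Combining a quantitative version of this with theorem \ref{local} gives the formula. A law of large numbers for volume in a different setting, that of random mapping tori and Heegaard splittings of fixed genus, is due to Viaggi \cite{V1}.

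\section{Estimates}

Let $L\subset M$ be a geodesic link and let $p\geq2$. Let $O_p$ be the orbifold with underlying space $M$ and singular locus $L$ of order $p$. Write $\Gamma$ for its fundamental group and $X$ for its universal cover. The metric of $M$ lifts to a metric on $X$ with cone angle $2\pi p$ over $L$. Thus $X$ is a CAT($-1$) manifold \cite{BH}, and $O_p$ is hyperbolic by the orbifold theorem \cite{BLP}. So $\Gamma$ also acts on $\HH^3$, with covolume $\Vol(O_p)$.

Let $\cT$ be a triangulation of $M$ containing $L$ as a full subcomplex. We call $\cT$ \emph{$\Lambda$--bounded} if it has at most $\Lambda$ simplices, and the metric of $M$ is $\Lambda$--bilipschitz to the path metric in which all simplices are regular with side 1. Lift $\cT$ to $X$. A $\Gamma$--equivariant operator $A$ on the $\ell^2$--chains of $X$ has the trace
$$\tr A=\sum_{\sigma\in\cT}\frac{\langle A\tilde\sigma,\tilde\sigma\rangle}{|\mathrm{Stab}(\tilde\sigma)|}.$$
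Dimensions of invariant subspaces are von Neumann dimensions, taken with this trace.

A \emph{block} is a subcomplex $Q$ homeomorphic to a closed 3--ball, such that the orbifold fundamental group of its interior injects into $\Gamma$. Consider the $\ell^2$--chains spanned by the open simplices in the orbifold universal cover of the interior of $Q$, with faces lying over $\partial Q$ omitted from the boundary map. Let $\Delta_k^Q$ be the Laplacians of this complex. For $t>0$ put
$$v_{p,t}(Q)=3\pi\sum_{k=0}^3(-1)^k\,k\,\tr\log(\Delta_k^Q+t).$$
This number depends only on $p$, $t$ and the simplicial pair $(Q,Q\cap L)$.

\begin{theorem}\label{local}
There is a universal constant $K$ with the following property. Suppose that $\cT$ is $\Lambda$--bounded, $2\leq p\leq\Lambda$ and $0<t\leq\Lambda^{-K}$. Let $Q_1,\dots,Q_m$ be blocks with disjoint interiors, and let $b$ be the number of open simplices of $\cT$ that lie in the interior of no block. Then
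$$\Bigl|\Vol(O_p)-\sum_j v_{p,t}(Q_j)\Bigr|\leq K\,b\,\log(1/t).$$
\end{theorem}

\noindent{\bf Remark}\quad Taking $t=\Lambda^{-K}$, the geometry of $L$ enters the error only through $\log\Lambda$. So the estimate is still useful when the tube radius is very small.

\medskip
The idea is to write the volume as a determinant, and to regard cutting along the boundaries of the blocks as a perturbation of small rank, as one does for amenable covers \cite{DM}. Such a perturbation can change a determinant greatly if there is too much spectrum near zero, and we will use negative curvature to rule this out. The formula for the volume is the computation of the $L^2$--torsion of a hyperbolic 3--manifold, due to Lott, Mathai, and Burghelea, Friedlander, Kappeler and McDonald.

\begin{theorem}[{\cite[Theorems 1.62, 3.149 and 3.152]{Lu}}]\label{torsion}
The combinatorial Laplacians $\Delta_k$ of $X$ are injective, and
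$$\Vol(O_p)=3\pi\sum_{k=0}^3(-1)^k\,k\,\tr\log\Delta_k.$$
\end{theorem}

This is stated in \cite{Lu} for manifolds. Passing to a torsion-free subgroup of finite index multiplies both sides by the index, so it holds for $O_p$.

\begin{proof}[Proof of theorem \ref{local}]
We need the following bound, whose proof we postpone.

\begin{lemma}\label{spectrum}
Let $N_k(x)$ be the dimension of the spectral subspace of $\Delta_k$ for the interval $[0,x]$. There is a universal $K_0$ such that $N_k(x)\leq\Lambda^{K_0}x^{1/4}$ for all $x>0$.
\end{lemma}

Integrating by parts, we get
$$0\leq\tr\log(\Delta_k+t)-\tr\log\Delta_k=\int_0^\infty\frac{t\,N_k(x)}{x(x+t)}\,dx\leq 5\Lambda^{K_0}t^{1/4},$$
which is at most 1 if $K$ is large.

Let $D=\partial+\partial^*$, and let $\Pi$ be the projection onto the span of the simplices lying over the interiors of the blocks. The kernel of $\Pi$ has dimension at most $b$. The quadratic forms of $D^2$ and $(\Pi D\Pi)^2$ agree on the subspace $\{x:\Pi x=x,\ \Pi Dx=Dx\}$, which has codimension at most $2b$. By the min-max principle, their spectral distribution functions differ by at most $2b$ in each degree. Both operators have norm at most $8\Lambda^2$. So in each degree the traces of $\log(D^2+t)$ and $\log((\Pi D\Pi)^2+t)$ differ by at most $2b\log(1+8\Lambda^2/t)$.

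The kernel of $\Pi$ contributes at most $b\log(1/t)$ in absolute value to the second trace. By the definition of a block, the preimage in $X$ of the interior of $Q_j$ is a disjoint union of copies of its universal cover. Hence the image of $\Pi$ contributes exactly $\sum_j\tr\log(\Delta_k^{Q_j}+t)$ in degree $k$. Now apply theorem \ref{torsion}.
\end{proof}

It remains to prove the lemma. As in the work of Gromov and Shubin \cite{GS}, we compare $X$ with $\HH^3$ by a chain homotopy. We have no bound on the distortion of lengths between these two spaces. However, Poincar\'e duality turns 1--cycles into 2--cocycles, so that only areas need to be estimated, and triangles in $X$ have bounded area.

\begin{proof}[Proof of lemma \ref{spectrum}]
The letter $P$ will denote various bounds of the form $\Lambda^{O(1)}$, with universal exponents. Note that $\Vol(O_p)\leq P$, by straightening the tetrahedra of $\cT$ in $\HH^3$.

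The operators $\Delta_0$ and $\Delta_3$ are Laplacians of infinite connected graphs. Let $u$ be a unit vector in the spectral subspace for $[0,\lambda^2]$. Summing the differences of $u^2$ along a ray from a vertex $v$ gives $u(v)^2\leq2\|u\|\,\|du\|\leq2\lambda$. So the diagonal entries of the spectral projection are at most $2\lambda$, which settles $k=0,3$.

By the Hodge decomposition, what remains is the restriction of $\Delta_1$ to the space $Z$ of $\ell^2$ 1--cycles. Suppose that $c\in Z$ lies in the spectral subspace for $[0,\lambda^2]$ and that $c=\partial u$. Then $\|c\|^2=\langle\partial^*c,u\rangle\leq\lambda\|c\|\,\|u\|$. It therefore suffices to find a closed invariant subspace of $Z$, of codimension at most $P\lambda^{1/2}$, in which every $c\neq0$ bounds a chain of norm less than $\|c\|/\lambda$.

\medskip
\emph{Straightening.} Let $C_k$ denote the finite real simplicial chains of $X$. Let $S_k$ be the real chain complex spanned by the ordered $(k+1)$--tuples of vertices. There is an equivariant chain map $s\colon S_k\to C_k$, $k\leq3$, which is the identity for $k=0$ and satisfies
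\begin{equation}\label{area}
\|s(x_0,\dots,x_k)\|_1\leq P\qquad(k=2,3).
\end{equation}
To construct it, join each pair of vertices by a geodesic. By Reshetnyak's majorization theorem \cite{Re}, a geodesic triangle bounds a 1--Lipschitz image of its comparison triangle in $\HH^2$, which has area less than $\pi$. Make one such choice for each orbit of triples, and average over its finite stabilizer. Fill the boundary of a quadruple by coning to a vertex. In a CAT($-1$) space, radial projection from distance $r_1$ to distance $r<r_1$ contracts lengths by $\sinh r/\sinh r_1$, so the cone has volume at most half the area of its base. Finally, turn these Lipschitz chains into simplicial chains by integrating the Whitney forms of the triangulation over them. These forms have norm at most $P$, and boundedly many are nonzero at each point. This gives \eqref{area}. The same argument shows that for an edge $e=[v,w]$, the cycle $e-s(v,w)$ bounds a chain of $\ell^1$--norm at most $P$.

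\medskip
\emph{Passing to $\HH^3$.} Let $f$ be an equivariant map from $\HH^3$ to the vertices of $X$, defined almost everywhere, which is constant on a Dirichlet domain. Fix a smooth radial bump function $\phi_w\geq0$ of integral 1, supported in the unit ball about $w\in\HH^3$. For a $k$--cochain $a$ on $X$, define a $k$--form on $\HH^3$ by
$$Aa=\int a\bigl(s(fw_0,\dots,fw_k)\bigr)\,\phi_{w_0}\,d\phi_{w_1}\wedge\dots\wedge d\phi_{w_k}\;dw_0\cdots dw_k.$$
Since $\int\phi_w\,dw=1$ and $\int d\phi_w\,dw=0$, we have $dA=A\delta$. Identify a simplex $\sigma$ with its indicator cochain. The form $A\sigma$ has compact support, so $A$ is a bounded operator from $\ell^2$ to $L^2$. For $k=2,3$, inequality \eqref{area} gives $\sum_\sigma|A\sigma|\leq P$ at every point of $\HH^3$. Integrating over a fundamental domain, we find that in these degrees
\begin{equation}\label{HS}
\|A\sigma\|_{L^1}\leq P\qquad\text{and}\qquad\tr A^*A\leq P.
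\end{equation}

\medskip
\emph{Duality.} For a vertex $v$, let $Jv$ be the 3--cochain given by a positively oriented tetrahedron containing $v$. For an edge $e$, let $Je$ be a 2--cochain with $\delta Je=J\partial e$, given by paths of the dual graph in the stars of the ends of $e$. After averaging over stabilizers, $J$ is equivariant, and $\|Je\|_1\leq P$. Define $\psi\colon C_k\to S_k$, $k=0,1$, by
\begin{align*}
\psi v&=\int\Bigl(\int_{\HH^3}\phi_{w_0}\,AJv\Bigr)(fw_0)\,dw_0,\\
\psi e&=-\iint\Bigl(\int_{\HH^3}\phi_{w_0}\,d\phi_{w_1}\wedge AJe\Bigr)(fw_0,fw_1)\,dw_0\,dw_1.
\end{align*}
These are finite chains, of $\ell^1$--norm at most $P$ by \eqref{HS}. Stokes' theorem gives $\partial\psi=\psi\partial$. The coefficients of $\psi v$ sum to $\int AJv$. For a torsion-free subgroup $\Gamma_0$ of finite index, $A$ induces the canonical isomorphism $H^3(X/\Gamma_0)\to H^3(\HH^3/\Gamma_0)$. So this sum is $\pm1$, and we orient $\HH^3$ to make it 1.

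Write $v*$ for the operation of prefixing $v$ to a tuple. For an edge $e=[v,w]$, the chain
$$y=\psi e+v*\psi v-w*\psi w-(v,w)$$
is a cycle of $\ell^1$--norm at most $P$. Thus $sy=\partial s(v*y)$, and $\|s(v*y)\|_1\leq P$ by \eqref{area}. Put $h_0v=s(v*\psi v)$. Combining $s(v*y)$ with the filling of $e-s(v,w)$, we obtain an equivariant map $h\colon C_1\to C_2$ with
$$\partial he=e-s\psi e+h_0\partial e,\qquad\|he\|_1\leq P.$$
All of these maps extend to bounded operators on $\ell^2$--chains, and $J$ and $h$ have operator norm at most $P$ by the Schur test. For $c\in Z$ we get
\begin{equation}\label{homotopy}
c=s\psi c+\partial hc.
\end{equation}

\medskip
\emph{Filling.} For $c\in Z$, the form $\omega=AJc$ is a closed $L^2$ 2--form. Suppose that $\omega=d\theta$ with $\theta\in L^2$. For each edge $e$,
$$\langle s\psi c,e\rangle=-\int Ae\wedge\omega=-\int A\delta e\wedge\theta.$$
So $s\psi c=-\partial A^*(\star\theta)$, where $\star$ is the Hodge star, and only the degree 2 part of $A$ is used.

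On closed 2--forms of $\HH^3$ the Laplacian has spectrum $\{\nu^2:\nu\geq0\}$, with Plancherel measure a constant multiple of $(1+\nu^2)\,d\nu$ \cite{CH}. For $0<\mu\leq1$, the spectral subspace for $[0,\mu^2]$ therefore has dimension at most $P\mu$. We impose three conditions on $c$:
\begin{itemize}
\item $c$ lies in the spectral subspace of $|AJ|$ for $[0,\mu^{-1/2}]$;
\item $\omega$ is orthogonal to the spectral subspace of the Laplacian for $[0,\mu^2]$, so that $\theta=d^*\Delta^{-1}\omega$ has norm at most $\|\omega\|/\mu$;
\item $\star\theta$ lies in the spectral subspace of $|A^*|$ for $[0,\mu^{-1/2}]$.
\end{itemize}
Each condition costs codimension at most $P\mu$; for the first and last this follows from \eqref{HS}. When they hold, \eqref{homotopy} shows that $c$ bounds a chain of norm at most $(\mu^{-2}+P)\|c\|$. Take $\mu=2\lambda^{1/2}$. If $\lambda\leq1/(4P)$, this gives the required subspace. For larger $\lambda$ the lemma is trivial, since $N_k\leq\Lambda$.
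\end{proof}

Blocks are supplied by convex sets.

\begin{lemma}\label{convex}
Let $Q\subset M$ be an embedded round ball or convex polyhedron whose boundary is transverse to $L$. Then the orbifold fundamental group of $Q$ injects into $\Gamma$.
\end{lemma}

\begin{proof}
Lift $Q$ to the universal cover of $M$, which we regard as an orbifold cover of $O_p$, and consider its $r$--neighborhoods. Along each lift of a component of $L$, the distance to $Q$ is convex, and strictly convex where it is positive. So as $r$ grows, the neighborhood changes only by acquiring new trivial arcs, at a discrete set of times. Each new arc adds a free factor $\ZZ/p$. Thus the group of $Q$ injects into the direct limit, which is a subgroup of $\Gamma$.
\end{proof}

\section{Applications}

To pass from orbifolds to the drilled manifold, we use a theorem of Futer, Kalfagianni and Purcell, together with Thurston's theorem that filling decreases volume.

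\begin{theorem}[{\cite[Theorem 1.1]{FKP}, \cite{Th}}]\label{fkp}
Let $L=\g$ be a simple closed geodesic. Then $\Vol(O_p)\leq\Vol(M_\g)$, and for $p\geq7$,
$$\Vol(O_p)\geq\bigl(1-(2\pi/p)^2\bigr)^{3/2}\Vol(M_\g).$$
\end{theorem}

Here the results quoted are applied to a manifold cover of $O_p$. The meridian has length at least 1 on the maximal cusp of $M_\g$, so the filling slopes in the cover have length at least $p$.

\begin{theorem}\label{main}
There is a universal constant $\kappa>0$ with the following property. Let $M$ be a closed orientable hyperbolic 3--manifold. All but a proportion $O(T^{-1/100})$ of the primitive closed geodesics $\g\subset M$ of length $\ell\leq T$ are simple and satisfy
$$\Vol(M_\g)=\kappa\,\frac{\ell^{3/2}}{\sqrt{\Vol(M)}}+O\bigl(\ell^{\frac32-\frac1{200}}\bigr).$$
The implied constants depend only on $M$.
\end{theorem}

We will cut $M$ into cubes which are small, but much larger than the distance between neighboring strands of $\g$, and triangulate all the cubes by the same rule. From now on, $C$ and implied constants may depend on $M$, but exponents written $O(1)$ and the constants $K_i$ do not. The \emph{Poisson process} means the isometry-invariant Poisson process of lines in $\RR^3$ with expected length 1 per unit volume.

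\begin{proof}[Proof of theorem \ref{main}]
Let $R$ be an integer which is large in terms of $M$, and let $R^{100}\leq T\leq R^{200}$. We consider geodesics with length in $(T-1,T]$. Put
$$\e=\sqrt{\Vol(M)/T},\qquad n=\Vol(M)/\e^3=T^{3/2}/\sqrt{\Vol(M)},\qquad\tau=(\log R)^2.$$

\emph{Cells and cubes.} Fix a geodesic triangulation of $M$. The hyperboloid model gives barycentric coordinates on each simplex in which geodesics are straight, and these agree on common faces. Cut along the planes where a barycentric coordinate is a multiple of $1/\lceil T^{1/4}\rceil$, and call the pieces \emph{charts}. On each chart choose an affine map $F$ to $\RR^3$, with integer coefficients of size $O(1/\e)$, which is $(1+O(T^{-1/4}))$--bilipschitz for the metric of $M$ magnified by $1/\e$.

The unit grid of $\RR^3$ cuts the charts into $O(n)$ convex \emph{cells}, each meeting boundedly many others. Their vertices have rational coordinates with denominators $R^{O(1)}$. A \emph{cube} is a cube of the grid $R\ZZ^3$ lying in the interior of a chart. There are $nR^{-3}(1+O(RT^{-1/4}))$ cubes, and $O(nRT^{-1/4})$ cells lie outside them.

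Call a closed geodesic \emph{generic} if
\begin{enumerate}
\item[(a)] it stays at distance at least $T^{-3}$ from the edges of the cells, crosses their faces at angles at least $T^{-3}$, and meets each ball of radius $T^{-3}$ in at most one arc;
\item[(b)] it meets each cell in at most $\tau^3$ arcs.
\end{enumerate}
In particular, a generic geodesic is simple.

\medskip
\emph{The triangulation.} Let $\g$ be generic, and let $q=R^{K_1}$ with $K_1$ a large integer. Move each point where $\g$ crosses a face by at most $1/q$ in the coordinates $F$, within that face, to a rational point with denominator $R^{O(1)}$. In the cubes we require the new point to lie in $q^{-1}\ZZ^3$. Joining the new points by segments gives a polygon $\g'$, which we call a \emph{rounding} of $\g$.

There is a 2--bilipschitz homeomorphism of $M$ which preserves each cell and takes $\g$ to $\g'$. To see this, extend the displacement of each crossing point over its face by a bump function, and along each arc linearly. By (a) and the rationality of the cells, all distances and angles involved are at least $R^{-O(1)}$, with an exponent independent of $K_1$. So for large $K_1$ the displacement has a very small Lipschitz constant. Extend it over each cell by Kirszbraun's theorem, and add it to the identity.

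For each segment of $\g'$ and each coordinate axis not parallel to it, cut the cell containing the segment by the plane through the segment parallel to that axis. The intersections of the faces of the resulting convex polyhedra form a regular cell complex, with $\g'$ in its 1--skeleton. Take its barycentric subdivision, using as the center of each face the average of a maximal affinely independent set of its vertices. All vertices have denominators $R^{O(1)}$, so all simplices have volume at least $R^{-O(1)}$. Carrying this triangulation back by the homeomorphism, we get an $R^{K_2}$--bounded triangulation $\cT$ of $(M,\g)$. The number of simplices in a cell is bounded by a polynomial in the number of arcs in that cell and its neighbors, and hence by $\tau^{O(1)}$.

Take $p=R$ and $t=R^{-KK_2}$. Removing the outer layer of cells from a cube $Q$ leaves a block, by lemma \ref{convex}. Let $v(Q)$ be the value of $v_{p,t}$ on this block. It depends only on $F(\g'\cap Q)$. In the notation of theorem \ref{local}, we have $b\leq n\tau^{O(1)}/R$, and also $\Vol(O_R)\leq n\tau^{O(1)}$. Theorems \ref{local} and \ref{fkp} therefore give
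\begin{equation}\label{sum}
\Vol(M_\g)=\sum_Q v(Q)+O(nR^{-1/2})
\end{equation}
for every generic $\g$ and every rounding.

\medskip
\emph{The limit.} Given finitely many chords of $[0,R]^3$, round their crossing points to the nearest points of $q^{-1}\ZZ^3$, and let $w$ be the value of $v$ given by the rule above. Set $w=0$ if some unit cube meets more than $\tau^3$ chords, or if the rounded arcs are not disjoint arcs crossing the faces in their interiors. Then $|w|\leq R^3\tau^{O(1)}$. Put
$$a(R)=R^{-3}\,\EE w,$$
where the expectation is over the Poisson process. This does not depend on $M$ or $T$. The following two lemmas are proved in sections \ref{random} and \ref{positive}.

\begin{lemma}\label{typical}
All but a proportion $O(1/R)$ of the primitive closed geodesics with length in $(T-1,T]$ are generic and have a rounding for which
$$\sum_Qv(Q)=a(R)\,n+O(n/R).$$
Taking $T=R^{100}$, one can choose such a geodesic $\g_R$ for each large $R$ so that, in addition:
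\begin{enumerate}
\item $\cT$ has $O(n)$ simplices;
\item the strands of $\g_R$, seen in the coordinates $F$ from a uniformly random point of $M$, converge in distribution to the Poisson process as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lower}
For such a sequence, $\liminf_{R\to\infty}\Vol(M_{\g_R})/n>0$.
\end{lemma}

By \eqref{sum} and lemma \ref{typical}, all but a proportion $O(1/R)$ of the geodesics satisfy
\begin{equation}\label{almost}
\Vol(M_\g)/n=a(R)+O(R^{-1/2}).
\end{equation}
If $R\leq R'\leq R^2$, then $T=(R')^{100}$ is allowed for both $R$ and $R'$, and some geodesic satisfies \eqref{almost} for both. Hence $|a(R)-a(R')|=O(R^{-1/2})$. Summing along $R,R^2,R^4,\dots$, we see that $a(R)$ has a limit $\kappa$, with $a(R)=\kappa+O(R^{-1/2})$. Lemma \ref{lower} shows that $\kappa>0$.

Given $T$, take $R=\lfloor T^{1/100}\rfloor$. Then \eqref{almost} proves the theorem for lengths in $(T-1,T]$. The number of closed geodesics grows exponentially with the length, so the statement for all lengths up to $T$ follows.
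\end{proof}

\begin{corollary}
For every $M$ and every constant $B$, the inequality $\Vol(M_\g)\leq\Vol(M)+B\ell$ fails for almost every closed geodesic in $M$. The typical value of $\Vol(M_\g)/\ell^{3/2}$ determines $\Vol(M)$, and it is largest precisely for the Weeks manifold.
\end{corollary}

\begin{proof}
This is immediate from theorem \ref{main}, since the Weeks manifold is the unique closed orientable hyperbolic 3--manifold of least volume \cite{GMM}.
\end{proof}

\section{Random geodesics}\label{random}

\begin{proof}[Proof of lemma \ref{typical}]
We first treat the geodesic segment of length $T$ whose initial vector is chosen with Liouville measure. Call a quantity \emph{negligible} if it is $O(R^{-k})$ for every $k$. For example, $e^{-c\tau}$ is negligible for each $c>0$.

\medskip
\emph{Mixing.} Write the initial frame as $xu_z$, where $x$ is a random frame of $M$, $u_z$ is the unstable horospherical flow, and $z$ is uniform in the unit square. Let $\cF_t$ be the $\sigma$--algebra generated by $x$ and by the dyadic square of side comparable to $e^{-t-\tau}$ containing $z$. Orbits in one atom of $\cF_t$ stay $O(e^{-\tau})$--close up to time $t$.

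Unit squares in unstable horospheres equidistribute exponentially fast under the flow, uniformly in their position \cite[Proposition 2.4.8]{KM}. That result is stated for smooth weights and test functions; mollifying gives it for squares and Lipschitz functions, with a smaller exponent. So if $\xi_s$ is the tangent vector to the segment at time $s$, then
\begin{equation}\label{mix}
\Bigl|\EE\bigl(\varphi(\xi_s)\mid\cF_t\bigr)-\int\varphi\Bigr|\leq Ce^{-c\tau}\|\varphi\|_{\rm Lip}\qquad(s\geq t+2\tau).
\end{equation}

Let $B,B'$ be balls of radius $r\in[T^{-4},T^{-1/4}]$, either equal or at distance at least $\frac12T^{-1/8}$. We claim that, during a time interval $I$ of length at least 1,
\begin{equation}\label{pairs}
\EE\,\#\{\text{pairs of distinct visits, to $B$ and to $B'$}\}\leq Cr^4\bigl(|I|^2+|I|\,T^{1/4}\bigr).
\end{equation}
A visit to a ball spends time at least $r$ in the ball of twice the radius. So \eqref{mix} bounds the contribution of visits at least $4\tau$ apart by $Cr^4|I|^2$. For the others, lift to $\HH^3$. A lift of $B'$ at distance $d$ has visual measure $O(r^2/\sinh^2d)$ as seen from $2B$. The number of lifts within distance $d$ is $O(e^{2d})$. So the sum of the visual measures over $0<d\leq4\tau+1$ is $O(r^2(\tau+T^{1/4}))$. Multiplying by $O(r^2|I|)$ proves the claim.

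\medskip
\emph{Genericity.} With probability $1-O(1/T)$, the segment satisfies (a) with $2T^{-3}$ in place of $T^{-3}$. Indeed, the edges of the cells have total length $O(T)$ and the faces have total area $O(T^{1/2})$. So the expected number of close approaches to an edge, and of crossings at a small angle, is $O(1/T)$. For the last condition, cover $M$ by $O(T^9)$ balls of radius comparable to $T^{-3}$ and apply \eqref{pairs}.

The segment also satisfies (b), with $\tau^3/3$ in place of $\tau^3$, outside an event of negligible probability. Divide time into unit intervals, and sort them by their residue modulo $\lceil4\tau\rceil$. By \eqref{mix}, applied to a slightly enlarged ball, the probability that $k$ given intervals in one class all contain visits to a given cell is at most $(C\e^2)^k$. So the probability that some $k=\lceil\tau\rceil$ intervals in one class do so is at most $C^k/k!$, which is negligible. A unit interval contains boundedly many visits, so each cell is visited $O(\tau^2)$ times.

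\medskip
\emph{Poisson approximation.} Let $U$ be one cube, or the union of two cubes at distance at least $T^{-1/8}$. Fix $K_3$. We claim that the chords of the segment in $U$ can be coupled with independent Poisson processes, one for each cube, so that with probability $1-O(T^{-1/10})$ the chords correspond bijectively, and corresponding entry vectors are within $R^{-K_3}$ in the coordinates $F$.

Let $\Sigma$ be the set of unit vectors pointing into $U$ along $\partial U$. Let $m$ be the flux measure on $\Sigma$, so that the expected number of entries through $Y\subset\Sigma$ during $I$ is $|I|\,m(Y)$. By the choice of $\e$, the measure $Tm$ agrees with the intensity of the Poisson process up to a factor $1+O(T^{-1/4})$. Its total mass is $O(R^2)$. So, at a cost of $O(R^2T^{-1/4})$, we may use the intensity $Tm$.

Partition $\Sigma$ into polynomially many coordinate boxes $Y$ of diameter at most $R^{-K_3}$. Divide $[0,T]$ into $\lfloor\sqrt T\rfloor$ equal intervals, and remove the first $4\tau$ units from each to get intervals $I_j$. The probability that there is an entry in a removed part, or that the segment begins or ends in $U$, is $O(R^2\tau T^{-1/2})$. Let $N_j(Y)$ count the entries through $Y$ during $I_j$, and let $N_j=N_j(\Sigma)$. Let $\cF$ be the $\sigma$--algebra at the end of $I_{j-1}$.

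For a small $c'>0$, we may disregard entries within $e^{-c'\tau}$ of the boundary of a box or of an interval, since they occur with negligible probability. The earlier counts are then determined by $\cF$. Approximating $N_j(Y)$ by time integrals of Lipschitz functions supported in flow boxes, we see from \eqref{mix} that $\EE(N_j(Y)\mid\cF)-|I_j|m(Y)$ is negligible. The conditional probability of exactly one entry, and that through $Y$, is $\EE(N_j(Y)\mid\cF)-\EE(N_j(Y)1_{N_j\geq2}\mid\cF)$. So the conditional law of $(N_j(Y))_Y$ differs in total variation from that of independent Poisson variables with means $|I_j|m(Y)$ by at most
$$C\,\EE\bigl(N_j(N_j-1)\mid\cF\bigr)+C\bigl(|I_j|m(\Sigma)\bigr)^2$$
plus a negligible amount. By \eqref{pairs} with $r=2R\e$, the expectations of these errors sum to $O(R^4T^{-1/2})$. Coupling one interval at a time proves the claim.

\medskip
\emph{Summing over cubes.} If $K_3$ is large, corresponding chords have the same rounding with probability $1-O(T^{-1/10})$. This is because a Poisson chord is unlikely to cross a face at a very small angle, or very near an edge or a point where the rounding changes. Let $w_Q$ be the value of $w$ on the chords of the segment in $Q$, taken to be zero if an endpoint lies in $Q$. Then
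$$\EE w_Q=R^3a(R)+O(R^3\tau^{O(1)}T^{-1/10}).$$
The covariance of $w_Q$ and $w_{Q'}$ is $O(R^6\tau^{O(1)}T^{-1/10})$, except for the proportion $O(T^{-3/8})$ of pairs at distance less than $T^{-1/8}$. Chebyshev's inequality now gives
\begin{equation}\label{lln}
\sum_Qw_Q=a(R)\,n+O(n/R)
\end{equation}
with probability $1-O(1/R)$. Call an initial vector \emph{typical} if its segment satisfies \eqref{lln} and the stronger forms of (a) and (b).

\medskip
\emph{Closing up.} There are at least $ce^{2T}/T$ primitive oriented closed geodesics with length in $(T-1,T]$ \cite{Ma}. Parametrize each by arc length. For such a $\g$ and an integer $0\leq j<T-2$, consider the set of vectors whose orbits stay within a fixed small distance of $s\mapsto\dot\g(j+s)$ for $0\leq s\leq T$. This set has measure at least $ce^{-2T}$. A vector lies in boundedly many of these sets, since the deck transformation corresponding to $\g$ must carry the beginning of its lifted segment to within bounded distance of the end. Hence, for all but a proportion $O(1/R)$ of the geodesics, nine tenths of these sets contain a typical vector.

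On $[\tau,T-\tau]$, the segment of such a vector is $O(e^{-\tau})$--close to $\g$ in the $C^1$ sense, after a shift of the parameter. Any two points of $\g$ are shadowed by one of these middle parts, and two of the middle parts cover $\g$. So $\g$ is generic. Fix one typical vector, and round the crossing points of $\g$ that it shadows in the same way as its own. Then $v(Q)=w_Q$, except in the $O(\tau/\e)$ cubes meeting the remaining part of $\g$ or of the segment. Thus \eqref{lln} gives the first statement of the lemma.

The same variance estimate and shadowing apply to the number of simplices in a block. For the Poisson process its expectation is $O(R^3)$, and the number $b$ of remaining simplices is $o(n)$. This gives (1). They also apply to the average, over base points in a cube, of a bounded Lipschitz function of the lines near the base point. A diagonal argument over a countable convergence-determining family of such functions gives (2).
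\end{proof}

\section{Positivity}\label{positive}

To bound the volume from below, we straighten an efficient fundamental cycle in $X$ and show that each simplex covers little volume on average. This is the method of Gromov and Thurston, carried out with barycentric simplices as in \cite{CW}. Here we have no uniform bound for the volume of a simplex, so we also have to control the lengths of the edges.

\begin{proof}[Proof of lemma \ref{lower}]
Take $p=2$ and $L=\g_R$, and magnify the metric of $X$ by $1/\e$. Then $X$ is CAT(0), the quotient $X/\Gamma$ has volume $n$, and the simplices of $\cT$ have bounded diameter. Let $V$ be the covolume of $\Gamma$ in $\HH^3$. By theorem \ref{fkp}, it suffices to prove $V\geq cn$. Passing to a subgroup of finite index, and multiplying $n$ by the index, we may assume that $\Gamma$ is torsion-free.

Let $0<\eta\leq\frac12$ and $k\geq2$. Call $x\in X$ \emph{$(\eta,k)$--good} if the following holds. For every geodesic $\alpha\colon[0,k]\to X$ starting within distance 1 of $x$, and every point or geodesic segment $Y$, the convex function $\beta(s)=d(\alpha(s),Y)$ satisfies
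$$\beta(0)\geq\eta\ \text{ and }\ |\beta'(0^+)|\leq1-\eta\quad\Longrightarrow\quad\beta'(k^-)\geq\beta'(0^+)+1/k.$$

\begin{lemma}\label{good}
For each $\eta$ there is a $k$ such that, for all large $R$, the $(\eta,k)$--good points make up at least nine tenths of the volume of $X/\Gamma$.
\end{lemma}

We prove this at the end. Choose $k_1$ by applying the lemma to $\frac12$. Let $\eta$ be small in terms of $k_1$, and choose $k_2$ for $\eta$. Put $\eta_1=\eta/(2k_2)$ and $\eta_2=\eta_1^2/8$, and choose $k_3$ for $\eta_2$. Let $E\subset X$ be the set of points which
\begin{itemize}
\item are $(\frac12,k_1)$--good, $(\eta,k_2)$--good and $(\eta_2,k_3)$--good;
\item are at distance at least $10\eta$ from the branch locus;
\item are centers of $k_3$--balls of volume at most $W$.
\end{itemize}
By lemma \ref{convex}, a ball in $X$ is determined by the strands near its center. So by lemma \ref{typical}(2), if $\eta$ is small and $W$ is large, each of the last two conditions fails on at most a tenth of the volume. Thus $\Vol(E/\Gamma)\geq n/2$ for large $R$.

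\medskip
\emph{The volume of a simplex.} The barycentric simplex with vertices $x_0,\dots,x_3\in X$ sends a point $\lambda$ of the standard simplex to the minimum point of $\sum\lambda_id(\cdot,x_i)^2$. It is Lipschitz, and its edges are geodesics \cite{Kl}. Its fibers are convex, so by the area formula it covers almost every point at most once. Let $E'$ be the set of points of $E$ in its image which are at distance more than $\eta$ from all its edges. We claim that
\begin{equation}\label{fat}
\Vol(E')\leq Ck_3^3W.
\end{equation}

Let $x\in E'$, and let $u_i$ be the unit vector at $x$ pointing to $x_i$. There is a probability vector $\mu=\mu(x)$ with $\sum\mu_iu_i=0$. First we show that $|u_i+u_j|>\eta_1$ for $i\neq j$. The directional derivatives of $d(\cdot,[x_i,x_j])$ along $u_i$ and $u_j$ are nonpositive, and by convexity their sum is at least $-|u_i+u_j|$. If $|u_i+u_j|\leq\eta_1$, then along $[x,x_i]$ this function decreases from at least $\eta$ to 0 with slope always in $[-\eta_1,0]$. The segment then has length at least $2k_2$, and this contradicts $(\eta,k_2)$--goodness.

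Now let $x'\in E'$ with $d(x,x')\geq k_3$, and let $u$ be the direction from $x$ to $x'$. There is an $i$ with $\mu_i\geq\frac1{10}$ and $|\langle u_i,u\rangle|\leq1-\eta_2$. Otherwise all the $u_i$ of weight at least $\frac1{10}$ would be within $\eta_1/2$ of $\pm u$. Both signs would occur, since $\sum\mu_iu_i=0$, contrary to the previous paragraph. By $(\eta_2,k_3)$--goodness, the slope of $\sum\mu_id(\cdot,x_i)$ along $[x,x']$ therefore increases from 0 at $x$ to at least $1/(10k_3)$ at $x'$. With the weights $\mu(x')$, the slope at $x'$ is 0. Hence $\|\mu(x)-\mu(x')\|_1\geq1/(10k_3)$. So a $k_3$--separated subset of $E'$ has at most $Ck_3^3$ points, which proves \eqref{fat}.

\medskip
\emph{Choosing the vertices.} Let $G\colon X\to\HH^3$ be an equivariant map which is straight on the simplices of $\cT$. We orient $\HH^3$ so that $G$ has degree 1. Choose equivariantly a point $x_\sigma$ in each tetrahedron $\sigma$. With $\phi$ as in the proof of lemma \ref{spectrum}, put
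$$c_z=\sum_\sigma\Bigl(\int_{G\sigma}\phi_z\,{\rm vol}\Bigr)\delta_{x_\sigma},\qquad z\in\HH^3.$$
This is a finitely supported signed measure of total mass 1. For a signed measure $c$ of mass 0, let $\|c\|$ be the supremum of its integrals against 1--Lipschitz functions.

When $z$ moves along a geodesic at unit speed, the derivative of $\phi_z{\rm vol}$ is $-d(\phi_z\,\iota_\zeta{\rm vol})$, where $\zeta$ is the Killing field translating along that geodesic. By Stokes' theorem,
$$\|c_z-c_{z'}\|\leq\int_{[z,z']}\rho,\qquad\rho(z)=C\sum_{\text{triangles }\sigma}\int_{G\sigma}\phi_z\,d{\rm Area}.$$
There are $O(n)$ orbits of triangles, each with image of area less than $\pi$. Thus
\begin{equation}\label{rho}
\int_{\HH^3/\Gamma}\rho\leq Cn.
\end{equation}

We now replace $c_z$ by a point, by a device borrowed from the theory of injective hulls \cite{La}. The function
$$\Phi_z(x)=\sup_{y\in X}\bigl(d(x,y)-\|c_z-\delta_y\|\bigr)$$
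is finite, convex and proper. Let $f(z)$ be the circumcenter of its minimum set. Then $f\colon\HH^3\to X$ is equivariant, measurable, and bounded on compact sets.

Let $\alpha\colon[0,l]\to X$ be the geodesic from $f(z)$ to $f(z')$, and put $D=\|c_z-c_{z'}\|$. Since $|\Phi_z-\Phi_{z'}|\leq D$, we have
$$\Phi_z(\alpha(l))\leq\Phi_z(\alpha(0))+2D.$$
Suppose that $\alpha(s_0)$ is within $\eta$ of $E$, where $0<s_0\leq l-k_1$. Choose $y$ attaining the supremum for $\Phi_z(\alpha(s_0))$ to within $\delta$, and let $\beta(s)=d(\alpha(s),y)$. Since $\alpha(0)$ minimizes $\Phi_z$, we have $\beta(s_0)\geq\beta(0)-\delta$, and so $\beta'(s_0^+)\geq-\delta/s_0$. For small $\delta$, it follows from $(\frac12,k_1)$--goodness that $\beta'\geq1/k_1-\delta/s_0$ beyond $s_0+k_1$. (If $\beta(s_0)<\frac12$ or $\beta'(s_0^+)>\frac12$, this is clear directly.) Letting $\delta\to0$ gives
$$\Phi_z(\alpha(l))\geq\Phi_z(\alpha(0))+(l-s_0-k_1)/k_1.$$
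Therefore $l-s_0\leq k_1(1+2D)$. Cover this final part of $\alpha$ by balls of radius $2\eta$ with centers spaced $\eta$ apart. Those that meet $E$ miss the branch locus, so they have volume $O(\eta^3)$. We conclude that
\begin{equation}\label{thin}
\Vol\{x\in E:d(x,\alpha)\leq\eta\}\leq C\eta^2k_1\bigl(1+\|c_z-c_{z'}\|\bigr).
\end{equation}

\medskip
\emph{Smearing.} Fix a regular tetrahedron in $\HH^3$ with side 1, vertices $z_0,\dots,z_3$ and volume $v_0$. Give $\Gamma\backslash{\rm Isom}^+(\HH^3)$ the Haar measure of total mass $V$. The translates of the tetrahedron form an alternating measure cycle representing $v_0$ times the fundamental class \cite[Chapter 6]{Th}. Let $\sigma_g$ be the barycentric simplex with vertices $f(gz_i)$. Integration of the 3--form $1_E\,{\rm vol}$ over barycentric simplices is an invariant alternating cocycle. Pull it back by $f$ and evaluate it on this cycle. Using \eqref{fat}, \eqref{thin} and \eqref{rho}, we obtain
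$$\frac{v_0n}2\leq v_0\Vol(E/\Gamma)=\Bigl|\int\!\!\int_{\sigma_g}1_E\,{\rm vol}\;dg\Bigr|\leq Ck_3^3WV+C\eta^2k_1(V+n).$$
The constant $C$ does not depend on $\eta$. Choosing $\eta$ so that $C\eta^2k_1\leq v_0/4$, we get $V\geq cn$.
\end{proof}

It remains to show that most points are good.

\begin{proof}[Proof of lemma \ref{good}]
Almost surely, a family $\cL$ drawn from the Poisson process has no two coplanar lines. It also meets every flat half-strip in $\RR^3$. To see this, fix $r$. The rectangles of width $1/r$ and length $s$ which meet the ball of radius $r$ are approximated to within $1/(100r)$ by $O(s^{O(1)})$ of them. With probability $1-e^{-cs}$, a given one is crossed near its middle by a line at an angle of at least $\pi/4$. Now let $s\to\infty$.

Suppose that the lemma fails for some $\eta$. By lemma \ref{typical}(2), Skorokhod's representation theorem and Fatou's lemma, there are $k_j\to\infty$, $R_j\to\infty$, and points $x_j$ which are not $(\eta,k_j)$--good, around which the strands converge to such a family $\cL$. By lemma \ref{convex}, the pointed spaces $(X,x_j)$ converge to the universal cover $X_\infty$ of $\RR^3$ with singular locus $\cL$ of order 2. We will show that $X_\infty$ contains an isometrically embedded flat half-strip, and then that this is impossible.

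Let $\alpha_j$, $Y_j$ and $\beta_j$ witness that $x_j$ is not good. After passing to a subsequence, $\alpha_j$ converges to a ray $\alpha$, and the slopes of $\beta_j$ converge to a constant $\nu$ with $|\nu|\leq1-\eta$. Fix $s>0$. We have $\liminf\beta_j(s)\geq\eta$. This is clear if $\beta_j'(0^+)\geq-2/k_j$. Otherwise the slope stays below $\beta_j'(0^+)/2$ on $[0,k_j]$, so $|\beta_j'(0^+)|\leq2\beta_j(0)/k_j$, and it follows again.

Join $\alpha_j(0)$ and $\alpha_j(s)$ to their nearest points on $Y_j$, and take limits of these two geodesics. By the first variation inequality and the upper semicontinuity of angles, the limits meet $\alpha[0,s]$ at angles at least $\arccos(-\nu)$ and $\arccos\nu$. These numbers are positive and sum to $\pi$, so the limits cannot end at a common point. They are therefore either asymptotic rays, or two sides of a quadrilateral whose other two angles are at least $\pi/2$. In either case they bound a flat convex region \cite[II.9.3 and II.2.11]{BH}. This region contains a parallelogram with sides $s$ and $\eta$ and angle $\arccos(-\nu)$ at $\alpha(0)$. Letting $s\to\infty$, we obtain a flat half-strip $S\subset X_\infty$.

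The projection $S\to\RR^3$ is locally an affine isometry away from the branch lines. Each branch line meets $S$ in a convex set, and these sets are disjoint and locally finite. Suppose that one of them is a point $y$ in the interior of $S$, or has such a point as an endpoint. Its complement in a small disk about $y$ is connected, so the whole disk projects to a flat disk. The corresponding line of $\cL$ does not contain a diameter of this disk, so it crosses the disk transversely. But then a meridian lifts to a closed loop in $X_\infty$, which is false.

So the branch lines meet the interior of $S$ in disjoint complete chords. If there were two chords, then two adjacent ones would bound a common flat piece, and would project into distinct coplanar lines of $\cL$. Hence there is at most one. A smaller half-strip then projects to a flat half-strip in $\RR^3$ disjoint from $\cL$, a contradiction.
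\end{proof}

\noindent{\bf Remark}\quad One may think of $\kappa$ as the hyperbolic volume, per unit of Euclidean volume, of the complement of the Poisson lines. We have not constructed a hyperbolic structure on that complement. It is natural to ask whether it has a canonical one, and whether the manifolds $M_\g$, based at random points, converge to it.

\end{document}
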